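\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Earc}{\mathcal{E}_{\mathrm{arc}}}
\newcommand{\Econf}{\mathcal{E}_{\mathrm{conf}}}
\newcommand{\Elip}{\mathcal{E}_{\mathrm{lip}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SK}{\mathcal{S}_K}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BMOA}{\mathrm{BMOA}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tg}{\tilde{\gamma}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
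\numberwithin{equation}{section}

\begin{document}

\title{Contractibility of the spaces of chord-arc curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a chord-arc curve through $\infty$, and let $\gamma$ parametrize it by arc length, by a Riemann map, or more generally with speed in $A_\infty$. In each case the functions $\log\gamma'$ form an open subset of a Banach space of functions of bounded mean oscillation.

We show that these three spaces of curves are contractible. In particular they are connected, which solves the connectedness problem for the manifold of chord-arc curves. We also show that every bi-Lipschitz embedding of the line in the plane is the restriction of a finite composition of bi-Lipschitz maps of the plane with constants arbitrarily close to one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a locally rectifiable Jordan curve through $\infty$, each of whose bounded subarcs is at most $M$ times as long as its chord. Such a curve is called \emph{chord-arc}. If $\gamma$ parametrizes $\Gamma$ by arc length or by a Riemann map, then $\log\gamma'$ belongs to $\BMO$, and the $\BMO$ norm compares two curves at all scales at once. Can $\Gamma$ be deformed into a straight line through chord-arc curves, continuously in this norm? We show that it can, with chord-arc constants controlled by $M$. Our main result is stronger: the space of chord-arc curves is contractible, in each of its three standard models (Theorem \ref{th:main}).\\

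These curves arise when one passes boundary values from one side of a curve to the other. E.~Schippers and W.~Staubach \cite{SS} showed that harmonic functions of finite Dirichlet energy are transmitted boundedly through any separating quasicircle in a compact Riemann surface. They point out that the problem is not well posed for data defined only almost everywhere, because the two harmonic measures of a quasicircle can have different null sets. For such data the natural class is that of chord-arc curves. Both harmonic measures are then $A_\infty$-equivalent to arc length \cite{JK}, and by a theorem of G.~David \cite{David84} these are exactly the locally rectifiable quasicircles on which the Cauchy integral, which solves the jump problem, is bounded on $L^2$. Quasicircles are parametrized by the universal Teichm\"uller space, which is contractible. Our theorem is the corresponding fact for the $L^2$ theory.\\

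David \cite{David82} showed that arc length parametrizations form an open subset of real $\BMO$, and R.~Coifman and Y.~Meyer \cite{CM} studied the Riemann map as an analytic function on this set. S.~Semmes \cite{Semmes88} described a neighbourhood of the line by means of Beltrami coefficients of small Carleson norm. K.~Astala and M.~Zinsmeister \cite{AZ} introduced the $\BMO$ Teichm\"uller space, in which the Riemann maps of chord-arc curves form an open subset. The question of connectedness goes back to this work, and to our knowledge has remained open; see \cite{AZ}, \cite{AG}, \cite{WM}. Chord-arc curves have been characterized through the Beurling transform by Astala and M.~J.~Gonz\'alez \cite{AG}, and through conformal welding by T.~Liu \cite{Liu}. H.~Wei and K.~Matsuzaki \cite{WM} showed that the Riemann mapping parametrization does not depend continuously on the arc length parametrization, so a path in one model need not give a path in another. The unfolding theorems of R.~Connelly, E.~Demaine and G.~Rote \cite{CDR} and J.~Pardon \cite{Pardon} provide length-preserving motions of curves, but no continuity which is uniform over all scales.\\

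A chord-arc curve is the image of $\R$ under a quasiconformal map whose Beltrami coefficient $\mu$ satisfies a Carleson condition. The difficulty is that this condition does not imply rectifiability \cite{Semmes86}, \cite{Bishop}, so nothing keeps the path $t\mu$ in the chord-arc class. We avoid intermediate multiples of $\mu$ as far as possible. To each location and scale we assign a \emph{depth}, which records how much distortion is met on the way down to it. We then erase $\mu$ on a periodic family of bands of depth, and widen the bands until they cover everything. At each moment the curve resembles the original curve at some scales and a line at others, and both are harmless. Each passage from one regime to the other may multiply length by a fixed factor. But by the John--Nirenberg inequality, only an exponentially small proportion of points descends through a full period. For a long period this outweighs the loss.\\

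Preserving arc length takes two further steps. We first correct the deformation so that it consists of bi-Lipschitz maps, and then restore unit speed by adding fine zigzags. The first step has a consequence of its own: a bi-Lipschitz embedding of $\R$ in $\C$ factors into bi-Lipschitz maps of $\C$ with small distortion (Theorem \ref{th:factor}). This answers, along a line, the factorization problem for planar bi-Lipschitz maps (see \cite{FH}). We make no claim about factoring a given map on the whole plane.\\

Several of our tools are adapted from earlier work. Lemma \ref{le:square} is a complex version of an estimate of R.~Fefferman, C.~Kenig and J.~Pipher \cite{FKP}. Extension by convolution is used as in \cite{Semmes88}, and local bounds by averages of $\mu$ are in the spirit of E.~Dyn'kin \cite{Dynkin}. The exponential estimate for dyadic martingales is that of \cite{CWW}, and the zigzags are a one-dimensional form of J.~Nash's corrugations \cite{Nash}.\\

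The letters $C$ and $c$ stand for positive constants, not necessarily the same at each occurrence, which depend only on the data of the statement being proved.

\section{Preliminaries}

\subsection{Quasisymmetric embeddings of the line}

We begin by fixing notation. Standard facts about quasiconformal maps can be found in \cite{AIM}.

Intervals are compact and non-degenerate. The right and left halves of $I$ are $I^+$ and $I^-$, and $\D(I)$ consists of $I$ and all intervals obtained from it by repeated bisection. A \emph{chain} is a sequence $I_0\supset I_1\supset\cdots$ in which each interval is a half of the preceding one. The mean of $u$ over $I$ is $\av{u}_I$. The space $\BMO$ consists of complex functions on $\R$ modulo constants, with norm $\|u\|_*=\sup_I\av{|u-\av{u}_I|}_I$. The upper half-plane is $\HH$. For $z=x+iy\notin\R$ we set $I(z)=[x-|y|,x+|y|]$. If a function satisfies $F(\bar z)=F(z)$, we write $F(I)$ for $F(z)$ when $I=I(z)$.

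Let $\gamma:\R\to\C$ be continuous and injective. For $I=[x_1,x_2]$ put
\[ \gamma_I=\frac{\gamma(x_2)-\gamma(x_1)}{x_2-x_1}. \]
The space of intervals is simply connected, so $\gamma_I$ has a logarithm $\ell_I$ which is continuous in $I$. Define $\delta_I^\pm=\delta_I^\pm(\gamma)$ and $D_I=D_I(\gamma)$ by
\[ \delta_I^\pm=\ell_{I^\pm}-\ell_I,\qquad e^{\delta_I^\pm}=1\pm D_I. \]
These numbers do not change if $\gamma$ is followed by a complex affine map.

Let $\SK$ be the set of restrictions to $\R$ of $K$-quasiconformal maps of $\C$ which fix $0$ and $1$. It is compact for the uniform chordal distance $d$, and convergence in $\SK$ is the same as locally uniform convergence. If $\gamma$ is the restriction of any $K$-quasiconformal map of $\C$, its rescalings
\[ \gamma^z(\xi)=\frac{\gamma(x+|y|\xi)-\gamma(x)}{\gamma(x+|y|)-\gamma(x)},\qquad z=x+iy\notin\R, \]
belong to $\SK$.

\begin{lemma}\label{le:increments}
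Let $\gamma$ and $\tg$ be restrictions of $K$-quasiconformal maps of $\C$. Let $I=I(z)$ and $\Delta^\pm=\delta^\pm_I(\tg)-\delta^\pm_I(\gamma)$. Then
\[ |\Delta^\pm|\le C\,d(\gamma^z,\tg^z),\qquad
|\Delta^++\Delta^-|\le C\,d(\gamma^z,\tg^z)\big(d(\gamma^z,\id)+d(\tg^z,\id)\big). \]
\end{lemma}

\begin{proof}
We may assume that $z=i$ and $\gamma,\tg\in\SK$. Then $D_I=(1+\gamma(-1))/(1-\gamma(-1))$, and $\gamma(-1)$ stays in a compact subset of $\C\setminus\{0,1\}$. So $D_I$ is Lipschitz on $\SK$, and $1\pm D_I$ are bounded away from zero. The functions $\delta^\pm_I$ are continuous on $\SK$, hence bounded and uniformly continuous. For nearby maps $\Delta^\pm$ is therefore the principal logarithm of $(1\pm D_I(\tg))/(1\pm D_I(\gamma))$, and the first estimate follows.

Near the identity $\delta_I^++\delta_I^-=\Log(1-D_I^2)$, and $D_I(\id)=0$. This gives the second estimate when both maps are near the identity. Otherwise it follows from the first.
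\end{proof}

We will use two extensions of $\gamma$ to the plane. Fix a complex-valued $\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$ and $\int\xi\psi(\xi)\,d\xi=i$, and set
\[ \Phi_1[\gamma](x+iy)=\int\gamma(x+y\xi)\psi(\xi)\,d\xi. \]
Next let $G_\pm$ be conformal maps of the upper and lower half-planes onto the left and right sides of $\gamma(\R)$, fixing $\infty$. On these half-planes let $\Phi_2[\gamma]$ be $G_\pm$ composed with the Beurling--Ahlfors extension \cite{BA}
\[ x+iy\mapsto\frac12\int_{-1}^1h(x+y\xi)\,d\xi+i\int_0^1\big(h(x+y\xi)-h(x-y\xi)\big)\,d\xi \]
of $h=G_\pm^{-1}\circ\gamma$.

Both extensions are continuous on $\C$ and $C^1$ off $\R$. Both commute with the rescalings above, and extend an affine map of $\R$ to a complex affine map. The map $\Phi_2[\gamma]$ is quasiconformal with constant depending only on $K$, and its differential is invertible off $\R$. Finally, \emph{the values and differentials of both extensions at $\pm i$ are continuous functions of $\gamma\in\SK$}. For $\Phi_1$ they are bounded linear functionals of $\gamma\in L^1[-1,1]$. For $\Phi_2$, normalize $G_\pm$ to fix $0$ and $1$. These maps have $K^2$-quasiconformal extensions to $\C$, so they depend continuously on $\gamma$ by normality and uniqueness, and hence so does $h$.

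\subsection{Spaces of chord-arc curves}

\begin{definition}
For $p>1$ and $B\ge1$, let $\E(p,B)$ be the set of non-constant, locally absolutely continuous maps $\gamma:\R\to\C$ such that
\begin{equation}\label{eq:RH}
\av{|\gamma'|^p}_I^{1/p}\le B|\gamma_I|\quad\text{for every interval } I.
\end{equation}
Let $\E$ be the union of these sets. Two maps are identified if they differ by a complex affine map of the target.
\end{definition}

Condition \eqref{eq:RH} is the conjunction of a reverse H\"older inequality and the chord-arc condition. Thus $\E$ consists of the parametrizations of chord-arc curves for which $|\gamma'|$ is an $A_\infty$ weight; these are the strongly quasisymmetric embeddings of \cite{Semmes88}. They are quasisymmetric, so by \cite{Tukia} they extend to $K$-quasiconformal maps of $\C$ with $K=K(p,B)$.

For almost every $x$, $\ell_I$ has a limit $\beta(x)$ as $I\ni x$ shrinks to $x$, and $e^\beta=\gamma'$. \emph{The notation $\log\gamma'$ always refers to this branch.} It belongs to $\BMO$ \cite{David82}, \cite{Semmes88}. We identify $\gamma$ with $\beta$, so that $\E$ is a subset of $\BMO$ and the identity map of $\R$ is the origin.

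\begin{definition}
$\Earc$ is the set of $\gamma\in\E$ with $|\gamma'|$ constant. $\Econf$ is the set of $\gamma\in\E$ which are boundary values of conformal maps of $\HH$. Both carry the $\BMO$ topology.
\end{definition}

The first is the manifold of David, Coifman and Meyer. The second is the chord-arc part of the $\BMO$ Teichm\"uller space, as the following classical theorem shows.

\begin{theorem}[see \cite{JK}, \cite{Zinsmeister}, \cite{WM}]\label{th:Lavrentiev}
Let $F$ map $\HH$ conformally onto one side of a chord-arc curve with constant $M$, with $F(\infty)=\infty$. Then $\gamma=F|_\R$ belongs to $\E(p,B)$, where $p$ and $B$ depend only on $M$. The function $\log F'$ belongs to $\BMOA$ and has boundary values $\log\gamma'$. The set $\Econf$ is open in $\BMOA$.
\end{theorem}

We need the openness of $\E$ in a quantitative form.

\begin{lemma}\label{le:open}
Given $p$ and $B$, there is an $r>0$ such that if $\beta\in\E(p,B)$ and $\|\eta\|_*<r$, then $\beta+\eta\in\E((1+p)/2,2B+1)$. The maps with $\gamma'=e^\beta$ and $\tg'=e^{\beta+\eta}$ satisfy
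\begin{equation}\label{eq:ratio}
\tg_I=\gamma_I\,e^{\av{\eta}_I}(1+\zeta_I),\qquad|\zeta_I|\le C\|\eta\|_*.
\end{equation}
Moreover $d(\gamma^z,\tg^z)\to0$ as $\|\eta\|_*\to0$, uniformly in $z$ and in $\beta\in\E(p,B)$.
\end{lemma}

\begin{proof}
Let $p_1=(1+p)/2$. For small $r$, the inequalities of H\"older and John--Nirenberg give
\begin{equation}\label{eq:perturb}
\av{|e^{-\av{\eta}_I}\tg'-\gamma'|^{p_1}}_I^{1/p_1}\le C\|\eta\|_*|\gamma_I|\le\tfrac12|\gamma_I|.
\end{equation}
This proves \eqref{eq:ratio} with $|\zeta_I|\le1/2$, and shows that $\tg\in\E(p_1,2B+1)$. A continuous logarithm of $\tg_I$ is $\ell_I+\av{\eta}_I+\Log(1+\zeta_I)$. Since $\zeta_I\to0$ as $I$ shrinks to almost any point, $\log\tg'=\beta+\eta$. Finally, \eqref{eq:perturb} on the interval $I(x+iAy)$ shows that $|\gamma^z-\tg^z|\le C(A)\|\eta\|_*$ on $[-A,A]$, for each $A\ge1$ and small $\|\eta\|_*$.
\end{proof}

In particular $\Earc$ is open in the space of purely imaginary $\BMO$ functions, and every compact subset of $\E$ lies in some $\E(p,B)$.

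\begin{lemma}\label{le:square}
If $\gamma\in\E(p,B)$, then $\sum_{I\in\D(I_0)}|D_I|^2|I|\le C|I_0|$ for every interval $I_0$.
\end{lemma}

\begin{proof}
The numbers $D_I$ are bounded, so $\frac12(|1+D_I|^p+|1-D_I|^p)\ge1+c|D_I|^2$ by strict convexity. Multiplying by $|\gamma_I|^p|I|$ and telescoping, we get
\[ c\sum_{I\in\D(I_0)}|D_I|^2|\gamma_I|^p|I|\le\int_{I_0}|\gamma'|^p\le B^p|\gamma_{I_0}|^p|I_0|. \]
Let $J_1,J_2,\dots$ be the maximal intervals $J\in\D(I_0)$ with $|\gamma_J|<\frac12|\gamma_{I_0}|$. The intervals contained in no $J_i$ then contribute at most $C|I_0|$ to the sum in the statement. If $G=I_0\setminus\bigcup J_i$, then
\[ |\gamma_{I_0}||I_0|\le\sum_i|\gamma_{J_i}||J_i|+\int_G|\gamma'|
\le\Big(\tfrac12+B\big(|G|/|I_0|\big)^{1-1/p}\Big)|\gamma_{I_0}||I_0|. \]
Hence $\sum|J_i|\le(1-c)|I_0|$. Repeat the argument in each $J_i$ and sum a geometric series.
\end{proof}

We will also use the theorem of J.~Garnett and P.~Jones on the distance to $L^\infty$.

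\begin{theorem}[\cite{GJ}]\label{th:GJ}
There is an absolute constant $C_0$ with the following property. Let $u$ be real and $\Lambda\ge1$, and suppose that for each interval $I$ there is a real $c_I$ with $\av{e^{\Lambda|u-c_I|}}_I\le A$. Then $u=u_1+u_2$, where $u_1,u_2$ are real, $\|u_1\|_\infty\le C(A)$ and $\|u_2\|_*\le C_0/\Lambda$.
\end{theorem}

One way to see the bound on $u_1$ is to note that $e^{\Lambda u}$ is an $A_2$ weight, hence a quotient of two $A_1$ weights with controlled constants \cite{Jones}. Each of these is comparable to its maximal function, whose logarithm has $\BMO$ norm at most an absolute constant \cite{CR}.

\subsection{Carleson majorants and depth}

The \emph{Whitney squares} are the squares $Q=J\times[|J|,2|J|]$, where $J$ is a standard dyadic interval, and their reflections in $\R$. We assign their edges so that they partition $\C\setminus\R$, and write $l(Q)=|J|$.

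\begin{definition}
A measurable function $m:\C\setminus\R\to[0,1]$ is \emph{admissible}, with constant $A$, if
\[ \sum_{Q\subset\{|w-x|<r\}}\big(\sup_Qm\big)^2\,l(Q)\le Ar\qquad\text{for all }x\in\R,\ r>0. \]
\end{definition}

Let $\sigma$ be the spherical measure of total mass one, and let $\sigma_z$ be its image under $w\mapsto x+|y|w$. Thus $\sigma_z$ has density $y^2/\pi(y^2+|w-x|^2)^2$. For $2<q<4$, the \emph{$q$-average} of $m$ is
\[ a(z)=\Big(\int m^q\,d\sigma_z\Big)^{1/q}. \]

\begin{lemma}\label{le:average}
The $q$-average of an admissible function is smooth and admissible, and satisfies $|y||\nabla a|\le Ca$. For every interval $I_0$,
\begin{equation}\label{eq:packing}
\sum_{I\in\D(I_0)}a(I)^2|I|\le C|I_0|.
\end{equation}
\end{lemma}

\begin{proof}
Smoothness and the gradient bound follow by differentiating the density. In particular the values of $a$ at points within bounded hyperbolic distance are comparable. It is therefore enough to show that the integral of $a^2\,dx\,dy/y$ over a half-disk $\{z\in\HH:|z-x_0|<r\}$, $x_0\in\R$, is at most $Cr$.

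For $z$ in this half-disk, the set $\{|w-x_0|\ge2r\}$ has $\sigma_z$-measure at most $y^2/r^2$. Put $s=4/q\in(1,2)$. Since $2/q<1$,
\[ a(z)^2\le(y/r)^s+\sum_Q\big(\sup_Qm\big)^2\sigma_z(Q)^{s/2}, \]
where $Q$ runs over the squares meeting $\{|w-x_0|<2r\}$. The first term contributes at most $Cr$. If $l=l(Q)$ and $x_Q$ is the real part of the centre of $Q$, then
\[ \iint_\HH\sigma_z(Q)^{s/2}\,\frac{dx\,dy}{y}\le C\iint_\HH\frac{(yl)^s}{(y+l+|x-x_Q|)^{2s}}\,\frac{dx\,dy}{y}\le Cl, \]
because $s>1$. Admissibility of $m$ completes the proof.
\end{proof}

Given $I_0$, each $x\in I_0$ outside a countable set lies in a unique chain $I_0\supset I_1\supset\cdots$. We regard
\[ S_n=\sum_{j<n}a(I_j)^2 \]
as a function of $x$. Expanding $S_n^k$ and applying \eqref{eq:packing} $k$ times, beginning with the smallest interval, gives $\av{S_n^k}_{I_0}\le k!\,C^k$. So there is a $c_0>0$, independent of $I_0$ and $n$, with
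\begin{equation}\label{eq:JN}
\av{e^{c_0S_n}}_{I_0}\le2.
\end{equation}
The next lemma provides a single function which keeps track of these sums along all chains.

\begin{lemma}\label{le:depth}
There is a real function $N$ on $\C\setminus\R$ with $N(\bar z)=N(z)$ and $|y||\nabla N|\le C_1$, such that along every chain
\begin{equation}\label{eq:depth}
C_1^{-1}(S_j-S_i)-C_1\le N(I_j)-N(I_i)\le C_1(S_j-S_i)+C_1,\qquad i\le j.
\end{equation}
\end{lemma}

We call $N$ the \emph{depth function} of $a$.

\begin{proof}
Let $\varphi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix $z_*\in\HH$ and set
\[ N(z)=\int_0^\infty\!\!\int_\R\Big[\varphi\Big(\frac{|z-\xi|}{v}\Big)-\varphi\Big(\frac{|z_*-\xi|}{v}\Big)\Big]a(\xi+iv)^2\,\frac{d\xi\,dv}{v^2}. \]
The function $\varphi(|z-\xi|/v)$ is $C/v$-Lipschitz in $z$, and vanishes unless $v\ge|y|/2$ and $|\xi-x|\le2v$. Since $a\le1$, the integral converges and $|\nabla N|\le C/|y|$.

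It suffices to prove \eqref{eq:depth} for the pair $I_0,I_n$. In the integral for $N(I_n)-N(I_0)$, the range $v>|I_0|$ contributes $O(1)$ by the Lipschitz bound. The term belonging to $I_0$ contributes $O(1)$ on $v\le|I_0|$, and the term belonging to $I_n$ contributes $O(1)$ on $v\le|I_n|$. There remain the ranges $|I_{j+1}|<v\le|I_j|$, $j<n$, for the term belonging to $I_n$. There the cutoff equals $1$ for $\xi$ within $v/2$ of the centre of $I_n$, and $a(\xi+iv)$ is comparable to $a(I_j)$ on its support. So this range contributes an amount comparable to $a(I_j)^2$.
\end{proof}

\section{Deformation of chord-arc curves}

We now construct the deformations. For a Beltrami coefficient $\nu$ on $\C$, let $f^\nu$ be the quasiconformal map with coefficient $\nu$ which fixes $0$, $1$ and $\infty$. We abbreviate $\delta^\pm_I(f^\nu|_\R)$ to $\delta^\pm_I(\nu)$.

\subsection{Local dependence on the Beltrami coefficient}

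The shape of $f^\nu(\R)$ at a given location and scale is mostly determined by the nearby values of $\nu$. We need this with an error which is small \emph{relative to} $a(I)$, so that the errors can be summed. Below, $\|\cdot\|_s$ is the norm of $L^s(\sigma)$.

\begin{lemma}\label{le:sphere}
For each $k<1$ there are $q\in(2,4)$ and $\kappa\in(0,1)$ such that the following hold whenever $2<s\le q$ and $\|\nu\|_\infty\le k$.
\begin{enumerate}
\item The chordal distance from $f^\nu(w)$ to $w$ is at most $C\|\nu\|_s$ for every $w$.
\item If $0\le\phi\le1$ is measurable, then $\int\phi\circ(f^\nu)^{-1}\,d\sigma\le C\int\phi\,d\sigma+C\|\nu\|_s^s$.
\item $\sigma(f^\nu(E))\le C\sigma(E)^\kappa$ for every measurable set $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $q$ so that the Beurling transform $\mathcal{B}$ has norm less than $1/k$ on $L^s(\C)$ for $2\le s\le q$.

Suppose first that $\nu$ is supported in a fixed disk $\{|w|\le\rho\}$. The principal solution $f_0$ is the identity plus the Cauchy transform of $h=(1-\nu\mathcal{B})^{-1}\nu$, and $\partial f_0=1+\mathcal{B}h$. The norms of $h$ and $\mathcal{B}h$ in $L^s(\C)$ are at most $C\|\nu\|_s$. Since $s>2$ and $h$ is supported in the disk, $|f_0(w)-w|\le C\|\nu\|_s$. By compactness $|f_0(1)-f_0(0)|\ge c$. Hence $f^\nu=(f_0-f_0(0))/(f_0(1)-f_0(0))$ satisfies (1), and $1+|f^\nu(w)|$ is comparable to $1+|w|$. Its spherical Jacobian is therefore at most
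\[ C|1+\mathcal{B}h|^2\le C(1+|\mathcal{B}h|^s). \]
The right side gives (2). The left side and H\"older's inequality give (3), with exponent $1-2/q$.

The inversion $w\mapsto1/w$ is an isometry of the sphere which preserves $\{0,1,\infty\}$. So the same conclusions hold if $\nu$ is supported in $\{|w|\ge1/\rho\}$.

In general let $\nu_1$ be the restriction of $\nu$ to the unit disk, and write $f^\nu=f^{\nu_2}\circ f^{\nu_1}$. Then $|\nu_2|\circ f^{\nu_1}=|\nu-\nu_1|$, and $\nu_2$ vanishes on a disk $\{|w|<1/\rho\}$ with $\rho=\rho(k)$. Applying (2) to $\nu_1$ with $\phi=|\nu|^s$ gives $\|\nu_2\|_s\le C\|\nu\|_s$. All three statements now follow by composition, with $\kappa=(1-2/q)^2$.
\end{proof}

Given $0<k<1$, put $k_1=2k/(1+k^2)$, and let $q(k)$ be the exponent which Lemma \ref{le:sphere} assigns to $k_1$.

\begin{proposition}\label{pr:local}
Let $0<k<1$, let $m$ be admissible, and let $a$ be its $q(k)$-average. There is an $\alpha=\alpha(k)>0$ with the following property. Let $|\nu|,|\tilde\nu|\le\min(k,m)$, let $I=I(z)$, and suppose that either
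\[ \text{\rm(a)}\ \ \sigma_z(\{\nu\ne\tilde\nu\})^\alpha\le\varepsilon\qquad\text{or}\qquad\text{\rm(b)}\ \ |\nu-\tilde\nu|\le\varepsilon m. \]
Then $\Delta_I^\pm=\delta_I^\pm(\tilde\nu)-\delta_I^\pm(\nu)$ satisfy
\begin{equation}\label{eq:local}
|\Delta_I^\pm|\le C\varepsilon\,a(I),\qquad|\Delta_I^++\Delta_I^-|\le C\varepsilon\,a(I)^2.
\end{equation}
\end{proposition}

\begin{proof}
By rescaling we may take $z=i$. Write $q=q(k)$ and $a=a(i)=\|m\|_q$. By Lemma \ref{le:sphere}(1), both $f^\nu$ and $f^{\tilde\nu}$ are within $Ca$ of the identity.

Assume (a). Let $E=\{\nu\neq\tilde\nu\}$ and $s=(2+q)/2$. Write $f^{\tilde\nu}=f^\lambda\circ f^\nu$, so that $|\lambda|\circ f^\nu\le\min(k_1,Cm1_E)$. Apply Lemma \ref{le:sphere}(2), with exponent $q$, to $\phi=|\lambda|^s\circ f^\nu$. With H\"older's inequality this gives
\[ \|\lambda\|_s^s\le C\sigma(E)^{1-s/q}a^s+Ca^q. \]
Part (3) gives $\|\lambda\|_s^s\le C\sigma(E)^\kappa$. Since $\min(a^q,\sigma(E)^\kappa)\le a^s\sigma(E)^{\kappa(1-s/q)}$, we obtain
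\[ \|\lambda\|_s\le Ca\,\sigma(E)^\alpha,\qquad\alpha=\kappa(1/s-1/q). \]
By part (1) applied to $\lambda$, the distance between $f^\nu$ and $f^{\tilde\nu}$ is at most $C\varepsilon a$. Now \eqref{eq:local} follows from Lemma \ref{le:increments}.

Assume (b). Since (a) always holds with $\varepsilon=1$, we may suppose that $\varepsilon<k_1-k$. For $|\zeta|<(k_1-k)/\varepsilon$, the coefficient $\nu_\zeta=\nu+\zeta(\tilde\nu-\nu)$ is bounded by $\min(k_1,2m)$. The functions $\delta^\pm_I(\nu_\zeta)$ are holomorphic in $\zeta$. By Lemmas \ref{le:sphere}(1) and \ref{le:increments}, each is bounded by $Ca$ and their sum by $Ca^2$. The Schwarz lemma gives \eqref{eq:local}.
\end{proof}

\begin{corollary}\label{co:continuity}
In case {\rm(b)}, if $f^\nu|_\R$ and $f^{\tilde\nu}|_\R$ are points $\beta$ and $\tilde\beta$ of $\E$, then $\|\tilde\beta-\beta\|_*\le C\varepsilon$.
\end{corollary}

\begin{proof}
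Almost everywhere on an interval $I_0$, the function $\tilde\beta-\beta$ equals a constant plus
\[ \sum_{I\in\D(I_0)}\frac{\Delta_I^+-\Delta_I^-}{2}\,(1_{I^+}-1_{I^-})+\sum_{I\in\D(I_0)}\frac{\Delta_I^++\Delta_I^-}{2}\,1_I. \]
By \eqref{eq:local} and \eqref{eq:packing}, the first sum is an orthogonal series with mean square at most $C\varepsilon^2$, and the modulus of the second has mean at most $C\varepsilon$.
\end{proof}

\subsection{Quasiconformal extension of families}

Call a subset of a Banach space a \emph{finite-dimensional compact set} if it is compact and spans a finite-dimensional subspace. We represent such a family of curves by Beltrami coefficients with a common majorant.

\begin{proposition}\label{pr:extension}
Let $P\subset\E$ be a finite-dimensional compact set. There are $k\in(0,1)$, an admissible function $m$, and coefficients $\mu_\beta$, $\beta\in P$, such that
\begin{enumerate}
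\item $|\mu_\beta|\le\min(k,m)$, and $f^{\mu_\beta}|_\R$ is the point $\beta$ of $\E$;
\item for each $\varepsilon>0$ we have $|\mu_\beta-\mu_{\tilde\beta}|\le\varepsilon m$ whenever $\|\beta-\tilde\beta\|_*$ is small enough;
\item if $P\subset\Econf$, then each $\mu_\beta$ vanishes on $\HH$.
\end{enumerate}
If $P$ is a single point of $\E(p,B)$, then $k$ and the constant of $m$ depend only on $p$ and $B$.
\end{proposition}

\begin{proof}
We first find a majorant for the deviation of the curves from affine maps. We then use $\Phi_1$ where this majorant is small and $\Phi_2$ elsewhere.

Let $V$ be the complex span of $P$. In $V\cap\E$ choose a compact neighbourhood $P_1$ of $P$ and a compact neighbourhood $P_2$ of $P_1$. Then $P_2\subset\E(p,B)$ for some $p$ and $B$. Choose representatives of the elements of $V$ linearly. The integrals $\int_Ie^\beta$ are holomorphic on $V\cap\E$, by \eqref{eq:perturb} and Morera's theorem, and hence so is $D_I$. Thus $d_I=\sup_{P_1}|D_I|$ satisfies $d_I^2\le C\int_{P_2}|D_I|^2$, and Lemma \ref{le:square} gives
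\[ \sum_{I\in\D(I_0)}d_I^2|I|\le C|I_0|. \]
If $P$ is a point, (2) is vacuous and we simply take $P_1=P$. All constants below then depend only on $p$ and $B$.

Put $\tau=1-1/p$ and $b_I^2=\sum_{J\in\D(I)}d_J^2(|J|/|I|)^{1+\tau}$. Changing the order of summation shows that $\sum_{I\in\D(I_0)}b_I^2|I|\le C|I_0|$. Let $\gamma\in P_1$, and let $A_I$ be the affine map which agrees with $\gamma$ at the ends of $I$. On $I$, the difference $\gamma-A_I$ is a sum of tent functions, one on each $J\in\D(I)$, of height $|D_J||\gamma_J||J|/2$. By \eqref{eq:RH}, $|\gamma_J||J|\le B(|J|/|I|)^\tau|\gamma_I||I|$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:tents}
\int_I|\gamma-A_I|\le C|\gamma_I||I|^2\sum_{J\in\D(I)}d_J(|J|/|I|)^{1+\tau}\le Cb_I|\gamma_I||I|^2.
\end{equation}

On the two Whitney squares belonging to a dyadic interval $J$ let $m_0=\min(1,b_{5J})$, where $5J$ is the concentric interval five times as long. The intervals $5J$ are those of the form $2^n[j,j+5]$ with $j,n\in\Z$, and each is a half of another one. So those contained in an interval of length $r$ belong to boundedly many families $\D(I_0)$ with $|I_0|$ comparable to $r$. Hence $m_0$ is admissible. Let $a_0$ be its $3$-average. For $z$ in a square belonging to $J$ we have $I(z)\subset5J$ and $b_{5J}\le Ca_0(z)$. By \eqref{eq:tents} and quasisymmetry,
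\begin{equation}\label{eq:flat}
\inf_{A\text{ affine}}\int_{-1}^1|\gamma^z-A|\le Ca_0(z),\qquad\gamma\in P_1,\ z\notin\R.
\end{equation}
It follows that $d(\gamma^z,\id)\to0$ uniformly as $a_0(z)\to0$. Indeed, by Lemma \ref{le:average} we then have $a_0(x+iTy)\to0$ for each fixed $T>0$, so any limit of such rescalings in $\SK$ is affine on every interval $[-T,T]$.

Let $\varphi$ be the cutoff in the proof of Lemma \ref{le:depth}. For a small $\epsilon_0>0$, put
\[ \Phi=\Phi_2[\gamma]+\vartheta\,(\Phi_1[\gamma]-\Phi_2[\gamma]),\qquad\vartheta=\varphi(a_0/\epsilon_0), \]
with $\Phi=\gamma$ on $\R$. Note that $|y||\nabla\vartheta|\le C$ independently of $\epsilon_0$. If $a_0(z)>2\epsilon_0$, then $\Phi=\Phi_2$ near $z$. If $a_0(z)\le2\epsilon_0$, then after rescaling at $z$ the values and differentials of $\Phi_1$ and $\Phi_2$ at $\pm i$ are as close as we please to those of the identity, and so the same holds for $\Phi$. We can thus fix $\epsilon_0$ so that off $\R$
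\[ |\bar\partial\Phi|\le k|\partial\Phi|,\qquad|D\Phi|\le2|D\Phi_2|,\qquad|\Phi(z)-\Phi_2(z)|\le\tfrac12|\Phi_2(z)-\Phi_2(0)|, \]
with $k<1$ independent of $\gamma$. For the last inequality we used that $|\gamma(x+|y|)-\gamma(x)|\le C|\Phi_2(z)-\Phi_2(0)|$, by quasisymmetry of $\Phi_2$.

Since $\Phi$ is continuous on $\C$, the first two inequalities show that it is quasiregular. So $\Phi=g\circ f^{\mu_\beta}$, where $\mu_\beta=\bar\partial\Phi/\partial\Phi$ and $g$ is entire. The third shows that $\Phi$ is proper and of degree one. Hence $g$ is affine.

Where $a_0(z)<\epsilon_0$, the number $\mu_\beta(z)$ is the Beltrami coefficient of $\Phi_1[\gamma]$. It is at most $Ca_0(z)$ in modulus by \eqref{eq:flat}, and is holomorphic in $\beta$ on the interior of $P_1$. By Cauchy's estimate, $|\mu_\beta(z)-\mu_{\tilde\beta}(z)|\le Ca_0(z)\|\beta-\tilde\beta\|_*$ on $P$. Where $a_0(z)\ge\epsilon_0$, the number $\mu_\beta(z)$ is continuous in $\beta$ uniformly in $z$. This follows from the last assertion of Lemma \ref{le:open}, since the values and differentials of $\Phi_1$ and $\Phi_2$ at $\pm i$ are uniformly continuous on $\SK$. Thus (1) and (2) hold for $m=\min(1,Ca_0)$ with a sufficiently large $C\ge1/\epsilon_0$.

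Finally, if $P\subset\Econf$, replace $\Phi$ on $\HH$ by the conformal map with boundary values $\gamma$. The result is again quasiconformal, and (3) holds as well.
\end{proof}

\subsection{Erasing a Beltrami coefficient}

Fix $k\in(0,1)$ and an admissible function $m$. Let $a$ be the $q(k)$-average of $m$, and $N$ its depth function. For $L\ge2$ and $0\le t\le L$ define
\[ \chi_t(z)=\min\big\{1,\ \max\{0,\ \dist(N(z),L\Z)+1-t\}\big\}. \]
Then $\chi_0=1$, $\chi_L=0$ and $|\chi_t-\chi_{t'}|\le|t-t'|$. The following theorem is the key step.

\begin{theorem}\label{th:erase}
Let $|\mu|\le\min(k,m)$, and suppose that $\gamma=f^\mu|_\R$ belongs to $\E(p,B)$. Put $p_1=(1+p)/2$ and $\tg=f^{\chi_t\mu}|_\R$.
\begin{enumerate}
\item There are $L_0$ and $B_1$, depending only on $k$, $p$, $B$ and the constant of $m$, such that $\tg\in\E(p_1,B_1)$ for all $L\ge L_0$ and all $t$.
\item Suppose also that $|\gamma_I|\le M|\gamma_J|$ for all intervals $I,J$, and let $\Lambda\ge1$. There are $L_1\geq L_0$ and $A$, depending in addition on $M$ and $\Lambda$, such that for all $L\ge L_1$, all $t$ and all $I$,
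\[ \big\langle\exp\big(\Lambda\big|\log|\tg'|-\log|\tg_I|\big|\big)\big\rangle_I\le A. \]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\nu=\chi_t\mu$. Fix an interval $I_0$, and let $I_0\supset I_1\supset\cdots$ be the chain containing $x\in I_0$. Brackets without a subscript denote the mean over $x\in I_0$. We use an auxiliary number $R$ with $C_1+1<R\le L$. The curve $\tg$ does not depend on $R$, and the constants $C$ do not depend on $R$, $L$, $t$, $I_0$ or $n$.

\emph{Step 1: three kinds of intervals.} Call an interval $I$ \emph{kept} if $\dist(N(I),L\Z)\ge t+R$, \emph{erased} if $\dist(N(I),L\Z)\le t-R$, and \emph{transitional} otherwise. Let $I=I(z)$, and consider the hyperbolic disks of radius $(R-1)/C_1$ about $z$ and $\bar z$. On these disks $\nu=\mu$ if $I$ is kept, and $\nu=0$ if $I$ is erased. The $\sigma_z$-measure of the complement of the two disks depends only on $R$. Let $\varepsilon(R)$ be its $\alpha$th power, so that $\varepsilon(R)\to0$ as $R\to\infty$.

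Put $e_j=1$ if $I_j$ is kept, $e_j=0$ if it is erased, and $e_j=e_{j-1}$ if it is transitional, with $e_{-1}=0$. Put $\varepsilon_j=1$ if $I_j$ is transitional, and $\varepsilon_j=\varepsilon(R)$ otherwise. Both numbers are determined by $I_j$. By Proposition \ref{pr:local}(a), applied to $\nu$ and $e_j\mu$, the numbers $y_j^\pm=\re\big(\delta^\pm_{I_j}(\nu)-e_j\delta^\pm_{I_j}(\mu)\big)$ satisfy
\begin{equation}\label{eq:errors}
|y_j^\pm|\le C\varepsilon_ja(I_j),\qquad|y_j^++y_j^-|\le C\varepsilon_ja(I_j)^2.
\end{equation}
Choosing the sign according to whether $I_{j+1}$ is $I_j^+$ or $I_j^-$, we have
\begin{equation}\label{eq:split}
\log\frac{|\tg_{I_n}|}{|\tg_{I_0}|}=X_n+Y_n,\qquad
X_n=\sum_{j<n}e_j\log\frac{|\gamma_{I_{j+1}}|}{|\gamma_{I_j}|},\qquad Y_n=\sum_{j<n}y_j^\pm.
\end{equation}

\emph{Step 2: transitions are rare.} A \emph{run} is a maximal block of consecutive indices $j<n$ with $e_j=1$. Let $\rho_n$ be the number of runs, and let $V_n=\sum_{j<n}\varepsilon_ja(I_j)^2$. We claim that
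\begin{equation}\label{eq:count}
V_n+\rho_n\le\big(\varepsilon(R)+CR/L\big)S_n+CR.
\end{equation}
By \eqref{eq:depth}, the numbers $N(I_0),\dots,N(I_n)$ lie in an interval of length at most $C(1+S_n)$. Let $Z$ be the set of points of $\{t,-t\}+L\Z$ within distance $R$ of that interval. It has at most $C(1+S_n/L)$ elements.

If $I_j$ is transitional, then $N(I_j)$ is within $R$ of some $\zeta\in Z$. For a fixed $\zeta$, apply the lower bound in \eqref{eq:depth} to the first and last such indices. This shows that the sum of $a(I_j)^2$ over all of them is at most $CR$, which gives the bound on $V_n$.

Now consider any run but the last. Let $i$ be its first index, and $i'$ the index following it. Then $I_i$ is kept and $I_{i'}$ is erased. So some $\zeta\in Z$ lies between $N(I_i)$ and $N(I_{i'})$, at distance at least $R$ from each. By \eqref{eq:depth}, $N$ never drops by more than $C_1<R$ along a chain. Hence $N(I_i)<\zeta<N(I_j)$ for all $j\ge i'$. Different runs therefore give different points $\zeta$, and \eqref{eq:count} follows.

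\emph{Step 3: exponential integrability of the errors.} We claim that for every $\lambda\ge1$ there are $L(\lambda)$ and $C(\lambda)$, and a choice of $R$, such that
\begin{equation}\label{eq:exp}
\av{e^{\lambda(|Y_n|+\rho_n)}}\le C(\lambda)\qquad\text{for all }L\ge L(\lambda).
\end{equation}
Let $\theta=\pm2\lambda$. From \eqref{eq:errors} and $\cosh u\le e^{u^2/2}$ we get
\[ \tfrac12\big(e^{\theta y_j^+}+e^{\theta y_j^-}\big)\le\exp\big(C_2\lambda^2\varepsilon_ja(I_j)^2\big), \]
with $C_2$ independent of $\lambda$. Averaging over one generation at a time, we obtain $\av{\exp(\pm2\lambda Y_n-C_2\lambda^2V_n)}\le1$. By the Cauchy--Schwarz inequality,
\[ \av{e^{\pm\lambda Y_n+\lambda\rho_n}}\le\av{\exp(C_2\lambda^2V_n+2\lambda\rho_n)}^{1/2}. \]
Choose first $R$ and then $L(\lambda)\ge R$ so that $(C_2\lambda^2+2\lambda)(\varepsilon(R)+CR/L(\lambda))\le c_0$. Then \eqref{eq:exp} follows from \eqref{eq:count} and \eqref{eq:JN}.

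\emph{Step 4: the contribution of the original curve.} Let $w=|\gamma'|^p$ and
\[ W_n=\prod_{j<n}\big(\av{w}_{I_{j+1}}/\av{w}_{I_j}\big)^{e_j}. \]
Since $e_j$ is determined by $I_j$, we have $\av{W_n}=1$. Both $W_n$ and $e^{pX_n}$ telescope on each run, and $|\gamma_I|^p\le\av{w}_I\le B^p|\gamma_I|^p$. Therefore
\[ e^{pX_n}\le B^{p\rho_n}W_n. \]
Take $\lambda=pp_1(1+\log B)/(p-p_1)$ and $L_0=L(\lambda)$. By \eqref{eq:split}, H\"older's inequality and \eqref{eq:exp},
\[ \frac{\av{|\tg_{I_n}|^{p_1}}}{|\tg_{I_0}|^{p_1}}\le\av{W_n}^{p_1/p}\,\av{e^{\lambda(|Y_n|+\rho_n)}}^{1-p_1/p}\le C(\lambda)^{1-p_1/p}=:B_1^{p_1}. \]
The function $x\mapsto\tg_{I_n}$ is the derivative of a piecewise linear interpolant of $\tg$, and these interpolants converge uniformly to $\tg$ on $I_0$. As $p_1>1$, the map $\tg$ is absolutely continuous on $I_0$ and satisfies \eqref{eq:RH} there with constants $p_1$ and $B_1$. This proves (1).

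Under the hypothesis of (2), telescoping gives $|X_n|\le\rho_n\log M$. Apply \eqref{eq:exp} with $\lambda=\Lambda(1+\log M)$ and the corresponding $R$. Then let $n\to\infty$ in \eqref{eq:split} and use Fatou's lemma.
\end{proof}

\begin{corollary}\label{co:homotopy}
Let $P\subset\E$ be a finite-dimensional compact set, and let $k$, $m$, $\mu_\beta$ be as in Proposition \ref{pr:extension}. There are $p_1$, $B_1$ and $L_0$ such that for every $L\ge L_0$
\[ H(\beta,t)=\log\big(f^{\chi_t\mu_\beta}|_\R\big)' \]
defines a continuous map $H:P\times[0,L]\to\E(p_1,B_1)$, with
\[ H(\beta,0)=\beta,\qquad H(\beta,L)=0,\qquad\|H(\beta,t)-H(\beta,t')\|_*\le C|t-t'|. \]
If $P\subset\Econf$, then $H$ takes values in $\Econf$. If $P$ is a point of $\E(p,B)$, all constants depend only on $p$ and $B$.
\end{corollary}

\begin{proof}
Theorem \ref{th:erase}(1) shows that $H$ takes values in $\E(p_1,B_1)$. We have
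\[ |\chi_t\mu_\beta-\chi_{t'}\mu_{\tilde\beta}|\le|t-t'|\,m+|\mu_\beta-\mu_{\tilde\beta}|, \]
so continuity and the Lipschitz bound follow from Proposition \ref{pr:extension}(2) and Corollary \ref{co:continuity}. If $\mu_\beta$ vanishes on $\HH$, then so does $\chi_t\mu_\beta$.
\end{proof}

\subsection{Bi-Lipschitz embeddings}

The homotopy $H$ does not preserve arc length, or even the bi-Lipschitz property. We now repair the second defect. The point is that $B_1$ does not depend on $L$.

Let $\Elip$ be the set of $\beta=u+ib\in\E$ with $u$ bounded. Here $u$ is an actual function, $b$ is taken modulo constants, and we use the norm
\[ \|\beta\|_\sharp=\|u\|_\infty+\|b\|_*. \]
Its elements are the bi-Lipschitz embeddings of $\R$ in $\C$, up to rigid motions. If $\beta\in\E(p,B)$, the bi-Lipschitz constant is at most $Be^{\|u\|_\infty}$. Conversely, an $M$-bi-Lipschitz embedding lies in $\E(2,M^2)$.

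\begin{proposition}\label{pr:lip}
Every finite-dimensional compact set $P\subset\Elip$ can be contracted to $0$ inside a finite-dimensional compact subset of $\Elip$. An $M$-bi-Lipschitz embedding can be joined to $0$ by a polygonal path in $\Elip$ whose length and bi-Lipschitz constants are bounded in terms of $M$.
\end{proposition}

\begin{proof}
The elements of $P$ are uniformly bi-Lipschitz. Apply Corollary \ref{co:homotopy} to the image of $P$ in $\E$, and let $r$ be the radius which Lemma \ref{le:open} assigns to $p_1$ and $B_1$. Choose $\Lambda>\max(1,2C_0/r)$, and then take $L=L_1$ from Theorem \ref{th:erase}(2). By Theorem \ref{th:GJ}, for each $\tau\in P\times[0,L]$ there is a function $H^*(\tau)$ with
\[ \|\re H^*(\tau)\|_\infty\le C,\qquad\|H^*(\tau)-H(\tau)\|_*<r/2. \]
Choose a finite partition of unity $\{\phi_i\}$ on $P\times[0,L]$, and points $\tau_i$, such that $\|H(\tau)-H(\tau_i)\|_*<r/2$ on the support of $\phi_i$. Put
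\[ G(\tau)=\sum_i\phi_i(\tau)H^*(\tau_i). \]
Then $\|G(\tau)-H(\tau)\|_*<r$, so the segment from $H(\tau)$ to $G(\tau)$ lies in $\E$, with uniform constants. Now move $\beta$ along the segment to $G(\beta,0)$, then along $t\mapsto G(\beta,t)$, and finally along the segment from $G(\beta,L)$ to $0$. This homotopy stays in $\Elip$, and in the span of $P$ and the $H^*(\tau_i)$.

If $P$ is a single $M$-bi-Lipschitz embedding, then $r$, $L$ and the Lipschitz constant of $H$ depend only on $M$. So we can take the $\phi_i$ to be piecewise linear, with boundedly many break points. The vertices of the resulting path are bounded in the norm $\|\cdot\|_\sharp$, which proves the second statement.
\end{proof}

\begin{theorem}\label{th:factor}
For every $M\ge1$ and $\varepsilon>0$ there is an $n$ with the following property.Every $M$-bi-Lipschitz map $\gamma:\R\to\C$ is the restriction to $\R$ of a composition $g_n\circ\cdots\circ g_1$ of $(1+\varepsilon)$-bi-Lipschitz homeomorphisms of $\C$.
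\end{theorem}

\begin{proof}
Divide the path of Proposition \ref{pr:lip} into $n=n(M,\varepsilon')$ steps of length at most $\varepsilon'$. This gives uniformly bi-Lipschitz embeddings $\gamma_0=\id,\gamma_1,\dots,\gamma_n=\gamma$. Set
\[ g_j=\Phi_2[\gamma_j]\circ\Phi_2[\gamma_{j-1}]^{-1}. \]
The differential of $\Phi_2[\gamma_j]$ at $z\notin\R$ is $(\gamma_j)_J$ times that of $\Phi_2[\gamma_j^z]$ at $\pm i$, where $J=[x,x+|y|]$. By \eqref{eq:ratio}, $|(\gamma_j)_J/(\gamma_{j-1})_J|=1+O(\varepsilon')$. By the last assertion of Lemma \ref{le:open}, the differentials of $\Phi_2[\gamma_j^z]$ and $\Phi_2[\gamma_{j-1}^z]$ at $\pm i$ are uniformly close when $\varepsilon'$ is small, and they lie in a compact set of invertible matrices.

So for a suitable $\varepsilon'=\varepsilon'(M,\varepsilon)$, the differentials of $g_j$ and $g_j^{-1}$ have norm at most $1+\varepsilon$ almost everywhere. Both maps are quasiconformal, and hence they are $(1+\varepsilon)$-Lipschitz.
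\end{proof}

\subsection{Arc length and contractibility}

Reparametrization by arc length is not continuous in $\BMO$. We therefore keep the parameter, shrink the curve until its speed is at most one, and use up the missing length in zigzags. These must be finer than the features of the curve, which may occur at arbitrarily small scales.

\begin{lemma}\label{le:zigzag}
Let $P\subset\Elip$ be a finite-dimensional compact set. There is a continuous map $P\to\Earc$ which fixes every $\beta\in P$ with $\re\beta=0$.
\end{lemma}

\begin{proof}
For $\beta=u+ib\in P$, normalize $b$ to have mean zero on $[0,1]$. Define a function $\theta$ with values in $[0,\pi/2)$ by $\cos\theta=e^{u-\|u\|_\infty}$. Then $\theta\in L^\infty$ depends continuously on $\beta$, and $\theta=0$ if $u=0$. Let $\gamma'=e^{ib}\cos\theta$, so that $\gamma$ is a constant multiple of the embedding $\beta$. There are constants $c_1,T>0$ with $|\gamma_I|\ge c_1$ and $\tan\theta\le T$ for all $I$ and all $\beta\in P$. We will find a measurable $\omega:\R\to\{1,-1\}$, independent of $\beta$, such that
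\begin{equation}\label{eq:zigzag}
\beta\mapsto i(b+\omega\theta)
\end{equation}
takes values in $\Earc$. This map has the other required properties.

Call $I$ \emph{good} if $\av{|\gamma'-\gamma_I|}_I\le c_1/(2T)$ for every $\beta\in P$, and \emph{bad} otherwise. The exponential function is Lipschitz on the left half-plane. So if $x$ is a Lebesgue point of each member of a basis for the span of $P$, then all short intervals containing $x$ are good.

Let $O_0=\R$, and for $n\ge1$ let $O_n$ be the union of the interiors of the bad intervals of length at most $2^{-n}$. These sets decrease to a null set. Hence the sets $A_n=O_{n-1}\setminus O_n$, $n\ge1$, partition $\R$ up to a null set. If the interior of a bad interval $I$ meets $A_n$, then $2^{-n}<|I|$.

For fixed $n$ and $j\in\Z$, the functions $1_{I\cap A_n}\gamma'\tan\theta$ form a precompact subset of $L^1[j,j+1]$ as $I$ and $\beta$ vary. The Rademacher functions tend to zero weak-$*$ in $L^\infty$, and so uniformly on this subset. Let $\omega$ be a Rademacher function of sufficiently high order on each $A_n\cap[j,j+1)$. Summing over $j$, we can arrange that
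\[ \Big|\int_{I\cap A_n}\omega\gamma'\tan\theta\Big|\le c_12^{-n-2}\qquad\text{for all }I,\ n\text{ and }\beta. \]

Let $\tg'=e^{i(b+\omega\theta)}=\gamma'(1+i\omega\tan\theta)$. If $I$ is bad, summing over the $n$ with $2^{-n}<|I|$ gives $|\tg_I-\gamma_I|\le c_1/2$. If $I$ is good, then
\[ \big|\tg_I-\gamma_I\big(1+i\av{\omega\tan\theta}_I\big)\big|\le T\av{|\gamma'-\gamma_I|}_I\le c_1/2. \]
In both cases $\re(\tg_I/\gamma_I)\ge1/2$. Since $|\tg'|=1$, the map $\tg$ is the arc length parametrization of a chord-arc curve with constant at most $2/c_1$. Moreover $\ell_I+\Log(\tg_I/\gamma_I)$ is a continuous logarithm of $\tg_I$. Therefore
\[ \log\tg'=ib+\log\cos\theta+\Log(1+i\omega\tan\theta)=i(b+\omega\theta), \]
so \eqref{eq:zigzag} is the correct branch.
\end{proof}

We have now assembled everything needed for the main theorem.

\begin{theorem}\label{th:main}
The spaces $\E$, $\Econf$ and $\Earc$ are contractible, and in particular connected. In each of $\Econf$ and $\Earc$, a curve with chord-arc constant $M$ can be joined to the line through curves whose chord-arc constants are bounded in terms of $M$ alone.
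\end{theorem}

\begin{proof}
By Lemma \ref{le:open} and Theorem \ref{th:Lavrentiev}, each of the three spaces is an open subset of a Banach space. By Whitehead's theorem for metrizable Banach manifolds \cite{Palais}, such a set is contractible if every continuous map into it from a sphere $\mathbb{S}^n$, $n\ge0$, is null-homotopic. Using a partition of unity, we can approximate such a map uniformly by one whose image $P$ is a finite-dimensional compact set. By openness, the two maps are linearly homotopic. So it suffices to contract $P$.

For $\E$ and $\Econf$ this is Corollary \ref{co:homotopy}. If $P\subset\Earc$, regard it as a subset of $\Elip$ on which $\re\beta=0$. Proposition \ref{pr:lip} contracts it to $0$ inside a finite-dimensional compact set $P'\subset\Elip$. Compose this homotopy with the map $P'\to\Earc$ of Lemma \ref{le:zigzag}, which fixes $0$ and every point of $P$. This contracts $P$ in $\Earc$.

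For the last statement take $P$ to be a point. In $\Econf$, the constant $B_1$ of Corollary \ref{co:homotopy} bounds the chord-arc constants along the path, and it depends only on $M$ by Theorem \ref{th:Lavrentiev}. In $\Earc$ they are bounded by the number $2/c_1$ in the proof of Lemma \ref{le:zigzag}, which depends only on $M$ by Proposition \ref{pr:lip}.
\end{proof}

\end{document}
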